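\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{qn}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Perfect packings of symmetric graphs\\ without taking powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an exact version of the R\"odl nibble for symmetric hypergraphs. Suppose that a vertex-transitive $k$-uniform hypergraph has small codegrees and many small trades, and that the linear relations between its edges are spanned by short ones. We show that it has a perfect matching as soon as it has one with arbitrary integer weights. No expansion or local decodability is assumed, and the degree may be as small as $\exp(C(\log\log N)^2)$, where $N$ is the number of vertices. In particular, for a connected subgraph $H$ of a hypercube, divisibility is the only obstruction to a perfect $H$-packing of an abelian Cayley graph of such degree, unless $H$ is balanced and the host is nearly bipartite. The theorem also gives a tiling criterion for finite abelian groups, and it implies both the existence of designs and a conjecture of Bonamy, Morrison and Scott on tori. The main new tool is the reverse Minkowski theorem.
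\end{abstract}

\section{Introduction}

Let $G$ and $H$ be graphs. A \emph{perfect $H$-packing} of $G$ is a set of copies of $H$ whose vertex sets partition $V(G)$. A \emph{signed $H$-packing} assigns an integer, possibly negative, to each copy of $H$, so that the copies through any vertex have total weight $1$. Every perfect packing is a signed packing. The existence of a signed packing is a matter of linear equations over $\Z$, and it accounts for every divisibility obstruction. The simplest of these is that $|V(H)|$ must divide $|V(G)|$.

For highly symmetric $G$ one may hope that nothing else goes wrong. Answering a question of Offner, Gruslys~\cite{Gru} showed that an induced subgraph of a hypercube whose order is a power of $2$ perfectly packs all large hypercubes. Bonamy, Morrison and Scott~\cite{BMS} extended this to the tori $C_q^n$ with $q$ even. They found further divisibility obstructions when $q$ is odd and not a prime power, and conjectured that there are none for odd prime powers. Both positive results rest on the following theorem, which grew out of the proof of Chalcraft's conjecture by Gruslys, Leader and Tan~\cite{GLTan}.

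\begin{thm}[Gruslys, Leader and Tomon~\cite{GLT}]\label{th:glt}
Suppose that one multiset of induced copies of $H$ covers every vertex of $G$ exactly $r\ge1$ times, and another covers every vertex $1$ modulo $r$ times. Then some Cartesian power of $G$ has a perfect packing by induced copies of $H$.
\end{thm}

So a signed packing of a vertex-transitive graph gives a perfect packing of a large power of it. The proof works by slicing the product, and says nothing about the graph itself. Our aim is to dispense with the power. Throughout, we write
\[
D_C(N):=\exp\big(C(\log\log N)^2\big).
\]
Our first result replaces the torus by a Cayley graph of any abelian group. The group may be cyclic, and the generators may satisfy arbitrary relations.

\begin{thm}\label{th:cayley}
For every connected subgraph $H$ of a hypercube there is $C$ such that the following holds. Let $G$ be a Cayley graph of an abelian group $A$ of order $N\ge C$, with degree at least $D_C(N)$. Suppose that the two colour classes of $H$ have different sizes, or that $G$ cannot be made bipartite by deleting at most $C$ generators. Then $G$ has a perfect $H$-packing if and only if it has a signed one.

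A signed packing exists whenever $G$ is connected and $\Z_p^C$ is a quotient of $A$ for each prime $p$ dividing $|V(H)|$.
\end{thm}

Note that the second alternative always holds when $N$ is odd. Theorem~\ref{th:cayley} follows from a statement about arbitrary tiles.

\begin{thm}\label{th:abelian}
For every $k\ge2$ there is $C$ such that the following holds. Let $\cT$ be a family of $k$-subsets of an abelian group $A$ of order $N\ge C$, and let $D\ge D_C(N)$. Suppose that
\begin{itemize}
\item[(i)] for some probability distribution on $\cT$ we have $\Pr(a\in T-T)\le 1/D$ for all $a\ne0$;
\item[(ii)] no complex character of $A$ sums to zero on every member of $\cT$.
\end{itemize}
Then $A$ can be partitioned into translates of members of $\cT$ if and only if the constant function $1$ is an integer combination of indicator functions of such translates.
\end{thm}

For instance, (i) holds if some $D$ of the tiles have no non-zero difference in common between any two of them. Condition (ii) cannot be omitted (Proposition~\ref{pr:flux}).

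Our main theorem needs no group structure on the vertices. Let $\cH=(V,E)$ be a $k$-uniform hypergraph. A \emph{chain} is a vector $y\in\R^E$. Its \emph{size} is $\sum_e|y_e|$ and its \emph{boundary} is $\partial y:=\sum_e y_e\one_e\in\R^V$. A \emph{relation} is a chain with boundary $0$. A chain with boundary $\one_V$ is a \emph{fractional perfect matching} if it is non-negative, and a \emph{signed perfect matching} if it is integral. Consider the following conditions.
\begin{itemize}
\item[(A1)] \emph{Small codegrees.} There is a fractional perfect matching $x$ with $\sum_{e\ni v,w}x_e\le1/D$ for all distinct $v,w\in V$.
\item[(A2)] \emph{Trades.} Let $e,f$ be edges with $|e\cap f|=1$, and let $Z\subseteq V\setminus(e\cup f)$ with $|Z|\le D$. Then there are matchings $M^+\ni e$ and $M^-\ni f$, each with at most $K$ edges, which cover the same subset of $V\setminus Z$, and such that each edge of $M^-$ has at most one vertex in $e$.
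\item[(A3)] \emph{Short relations.} The real vector space of relations is spanned by integer relations of size at most $K$.
\end{itemize}

\begin{thm}\label{th:main}
For all $k,K\ge2$ there is $C$ such that the following holds. Let $\cH$ be a vertex-transitive $k$-uniform hypergraph on $N\ge C$ vertices which satisfies (A1)--(A3) with $D\ge D_C(N)$. Then $\cH$ has a perfect matching if and only if it has a signed perfect matching.
\end{thm}

Theorem~\ref{th:main} implies the conjecture of Bonamy, Morrison and Scott. Together with two known lemmas, it also implies Keevash's theorem~\cite{Kee} on the existence of Steiner systems (see Section~\ref{sec:further}). When there are no trades, it shows that the large power in Theorem~\ref{th:glt} can often be replaced by the third power.

\begin{thm}\label{th:cube}
For every graph $H$ there is $C$ such that the following holds. Let $G$ be a vertex-transitive graph on $N\ge C$ vertices. Suppose that the vertex sets of the copies of $H$ satisfy (A1) with $D\ge D_C(N)$, and that their indicator vectors span $\R^{V(G)}$. If $G$ has a signed $H$-packing, then $G^3$ has a perfect $H$-packing.
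\end{thm}

Let us compare Theorem~\ref{th:main} with earlier work. Condition (A1) alone gives an almost perfect matching, by the method of R\"odl~\cite{Rod} and Pippenger (see~\cite{PS}). Keevash and Mycroft~\cite{KM} identified the obstructions to a perfect matching in dense hypergraphs. Kuperberg, Lovett and Peled~\cite{KLP} used symmetry and a condition like (A3) to cover every vertex equally often, but with large multiplicity. The existence proofs for designs~\cite{Kee,GKLO,DP,Kee2} and subspace designs~\cite{KSS} reach multiplicity one by using the special structure of those hypergraphs. In particular they use forms of \emph{local decodability}, the property that a multiple of a single vertex is the boundary of a short chain. A recent general result on resolutions~\cite{Res} assumes a bounded right inverse for $\partial$, as well as bounded gadgets joining pairs of vertices.

These properties fail in general for the hypergraphs of Theorem~\ref{th:abelian}, whose diameter can be $N^{1-o(1)}$ and whose boundary maps can be nearly singular. We replace them by two new ingredients. The first uses the reverse Minkowski theorem of Regev and Stephens-Davidowitz~\cite{RS} to turn small real solutions of $\partial y=b$ into small integer solutions. The second produces the small real solution, by building the absorber and the nibble with one symmetric local rule. The overall plan of reserve, absorber, nibble and cover is that of~\cite{DP,Kee2}, and our use of trades follows~\cite{Kee2}.

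In Section~\ref{sec:main} we state four lemmas and deduce Theorem~\ref{th:main} from them. They are proved in Sections~\ref{sec:integer} and~\ref{sec:lemmas}. Section~\ref{sec:apps} contains the applications, and Section~\ref{sec:end} discusses the hypotheses.

\subsection{Notation}

In Sections~\ref{sec:main}--\ref{sec:lemmas}, $\cH$ is as in Theorem~\ref{th:main} and $\Gamma$ is its automorphism group. The words \emph{invariant} and \emph{equivariant} refer to $\Gamma$. Implicit constants depend only on $k$ and $K$. An event is \emph{very likely} if it has probability $1-N^{-\omega(1)}$. Put
\[
\ell:=\log N,\qquad \lambda:=\ell^3,\qquad m:=\lceil\ell^4\rceil,\qquad \delta:=\ell^{-2k-10},\qquad \varepsilon:=\delta^{2k}.
\]
As $C$ is large, each quantity of the form $\exp(O((\log\ell)^2))$ that we meet is at most $D^{1/10}$.

We write $\|\cdot\|$ for the Euclidean norm, and $g(e):=\sum_{v\in e}g(v)$ for $g\in\R^V$. By averaging, we may assume that $x$ in (A1) is invariant. Let $P(v,w):=\sum_{e\ni v,w}x_e$ for $v\ne w$, and $P(v,v):=0$. The symmetric matrix $P$ has entries at most $1/D$ and row sums $k-1$. A \emph{random edge at $v$} is an edge $e\ni v$ chosen with probability $x_e$. A \emph{flag} is a pair $(v,e)$ with $v\in e\in E$.

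\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

We will set aside a sparse random set $W$, build an absorber, and cover everything else apart from some $X\subseteq W$. The signed perfect matching shows that $\one_X$ is an integer combination of edges, but it gives no control over the coefficients. Most of the work goes into obtaining this control.

\subsection{Four lemmas}

Call an integer chain $y$ \emph{clean} if each $v$ in the support of $\partial y$ lies in exactly $|\partial y(v)|$ edges of $y$, and every other vertex lies in zero or two. Here an edge $e$ is counted $|y_e|$ times.

\begin{lem}\label{lem:clean}
Let $y$ be an integer chain of size at most $k^2+1$, and let $S$ be the support of $\partial y$. There are $\Omega(D)$ clean chains of size $O(1)$ with boundary $\partial y$, no two of which share a vertex outside $S$.
\end{lem}

A clean chain with boundary $\one_S$ is an \emph{absorber} for $S$. Its negative edges form a perfect matching of a set $Z$ disjoint from $S$, which we call its \emph{interior}. Its positive edges form a perfect matching of $Z\cup S$.

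The next lemma is the heart of the proof. Given $p,\nu\in[0,1]^E$, make the following choices independently.
\begin{itemize}
\item[(R1)] Put each vertex into $W$ with probability $\delta$.
\item[(R2)] Mark each edge $e$ \emph{blue} with probability $p_e$.
\item[(R3)] Mark each flag $(v,e)$ \emph{green} with probability $\lambda\delta^{1-k}x_e$, and give it a uniform label in $[0,1]$.
\item[(R4)] Mark each edge $e$ \emph{red} with probability $\nu_e$, and each flag $(v,e)$ \emph{red} with probability $x_e$.
\end{itemize}
For $v\notin W$, let $e_v$ be the edge of the lowest-labelled green flag $(v,e)$ with $e\setminus\{v\}\subseteq W$, if there is one. Form a list $\cF$ of edges, with repetitions allowed, as follows. Include the blue edges inside $W$. For each red edge $e$, and each red flag $(w,e)$ with $w\in W$, include $e$ and the edges $e_v$ for $v\in e\setminus W$.

\begin{lem}\label{lem:integer}
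There is an invariant $p\in[0,1]^E$ with $\delta^k\sum_ep_e=O(\delta\ell^{2k+1}N)$ such that, for any $\nu$, the following holds with probability $1-o(1)$. Suppose that $X\subseteq W$, that $\one_X$ is the boundary of an integer chain, and that $\one_X=\partial z$ for a real chain $z$ with
\begin{equation}\label{eq:dom}
|z_e|\le\nu_e+|e\cap W|\,x_e\qquad\text{for all }e\in E.
\end{equation}
Then $\one_X=\sum_{f\in\cF}a_f\one_f$ for some integers $a_f$ with $|a_f|\le m$.
\end{lem}

To find $z$ we use a right inverse of $\partial$. The functions $g_e$ below may be very large, but their sums over edges are small on average.

\begin{lem}\label{lem:inverse}
There is an invariant fractional perfect matching $x'$ with the following property. Let $\xi$ be an invariant fractional perfect matching, and put $\mu:=(x+x'+\xi)/3$. Then there is an equivariant family of functions $g_e\in\R^V$ $(e\in E)$, depending continuously on $\xi$, such that, with $\beta_e:=(\sum_f\mu_fg_e(f)^2)^{1/2}$,
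\begin{itemize}
\item[(i)] for every $b$ in the image of $\partial$, the chain $z_e:=x_eb(e)-\mu_e\ip{g_e}{b}$ has boundary $b$;
\item[(ii)] $\ip{g_e}{\one_V}=k-1$ and $|g_e(f)|\le\sqrt{3k}\,\beta_e$ for all $e,f\in E$;
\item[(iii)] $\sum_e\mu_e\beta_e^2=O(N/D)$.
\end{itemize}
\end{lem}

The last lemma gives concentration for symmetric local constructions.

\begin{defn}[Scheme]
A \emph{scheme} is a set of $N^{O(1)}$ \emph{pieces} on which $\Gamma$ acts. Each piece $i$ has a probability $\pi_i$, a non-empty set $V_i$ of $O(1)$ vertices, a set $E_i$ of edges inside $V_i$, and a set of at most $k+1$ other pieces, called its \emph{parents}. These data are equivariant, and we require that:
\begin{itemize}
\item the parents of $i$ have no parents, and their vertex sets lie in $V_i$ and have a connected intersection graph;
\item the parentless pieces containing a given vertex have total probability at most $\ell^{O(1)}$;
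\item the pieces with a given non-empty set of parents have total probability at most $\ell^{O(1)}$.
\end{itemize}
Independently, each piece $i$ is switched on with probability $\pi_i$ and receives a uniform label in $[0,1]$. A piece is \emph{present} if it and its parents are all on. The \emph{usage} $u_e$ of an edge is the expected number of present pieces $i$ with $e\in E_i$.
\end{defn}

\begin{defn}[Local set]
Join two vertices if they lie in a common present piece. A random set of vertices or edges is \emph{local} if it is given by an equivariant rule under which the membership of a vertex or edge depends only on the labelled present pieces within distance $O(\log\ell)$ of it. In a local set of edges we also require each member to lie in $E_i$ for some present $i$.
\end{defn}

\begin{lem}\label{lem:local}
The following hold in any scheme.
\begin{itemize}
\item[(i)] Let $Y$ be a local set of edges, and let $a\in\R^E$ satisfy $|a_e|\le\beta$ and $\sum_eu_ea_e^2\le\beta^2$. Then $\sum_{e\in Y}a_e$ is very likely within $D^{1/10}\beta$ of its mean. The same holds for a local set of vertices and $a\in\R^V$ with $\|a\|\le\beta$.
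\item[(ii)] Let $U$ be a local set of vertices with $\Pr(v\in U)=\rho$. Let $(v_1,\dots,v_t)$, where $t\le2k$, be a random tuple independent of the scheme, with $\Pr(v_i=v,\,v_j=w)\le1/(DN)$ for all $i\ne j$ and all $v,w$. Then $\Pr(v_1,\dots,v_t\in U)=\rho^t\pm D^{-1/2}$.
\end{itemize}
\end{lem}

\subsection{Building the matching}

We now deduce the theorem, leaving the lemmas until later.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that $\cH$ has a signed perfect matching.

A \emph{minus token at $v$} is a set $e\setminus\{v\}$ with $v\in e\in E$. A \emph{plus token at $v$} is a set $\bigcup_{w\in e\setminus\{v\}}(f_w\setminus\{w\})$, where $e\ni v$ and $f_w\ni w$ are edges, and the sets $e$ and $f_w\setminus\{w\}$ are pairwise disjoint. The indicator vector of a token at $v$ is $\pm\one_v+\partial y$, according to its sign, for an integer chain $y$ of size at most $k$. Choosing $e$ and the $f_w$ as random edges gives a \emph{random token}, except that disjointness fails with probability $O(1/D)$. Any given vertex lies in a random token with probability $O(1/D)$.

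A \emph{group} is a set of disjoint tokens of one of two kinds. A \emph{pair} consists of a plus token and a minus token at the same vertex. A \emph{bundle} for an edge $f$ consists of $k$ tokens of the same sign, one at each vertex of $f$. In both cases the union $S$ satisfies $\one_S=\partial y$ for an integer chain of size at most $k^2+1$. By Lemma~\ref{lem:clean} and averaging over $\Gamma$, there are equivariant distributions $\Pr_S$ on absorbers for $S$ of size $O(1)$, under which each vertex is in the interior with probability $O(1/D)$.

Our scheme has the following pieces. Here $p$ is given by Lemma~\ref{lem:integer}, $t_0:=\lceil8k\log(1/\varepsilon)\rceil$, and $J$ is a sufficiently large fixed power of $\ell$.
\begin{itemize}
\item[(P1)] One piece for each choice in (R1)--(R4).
\item[(P2)] For each $v$, each $j\le J$, each sign and each token of that sign at $v$, a piece whose probability is $\lambda$ times that of obtaining this token at random. Its vertex set is the token together with $v$.
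\item[(P3)] For each set of token pieces forming a group with union $S$, and each absorber $y$ in the support of $\Pr_S$, a piece with probability $1-\exp(-\lambda\Pr_S(y))$ carrying the edges of $y$. Its parents are the token pieces. For a bundle for $f$, we take one such piece for each piece of (P1) carrying $f$, and make the latter a further parent.
\item[(P4)] For each $0\le t<t_0$ and each edge $e$, a piece with probability $\varepsilon^{1-k}x_e$.
\item[(P5)] For each flag $(v,e)$, a piece with probability $\lambda\delta^{1-k}x_e$.
\end{itemize}

It remains to specify $\nu$. Given $\xi$ as in Lemma~\ref{lem:inverse}, put
\[
\nu_e:=\mu_e\big(2k\delta+D^{1/4}\beta_e\big).
\]
By Lemma~\ref{lem:inverse}(iii) and Cauchy--Schwarz, $\sum_e\nu_e\le3\delta N$. As $\nu$ is invariant, this gives $\nu_e\le3k\delta<1$. So we have a scheme, with bounds independent of $\xi$. Its usage $u$ is invariant and continuous in $\xi$, and $\partial u=c\one_V$ with $0<c\le\ell^{O(1)}$. By Brouwer's theorem, the map $\xi\mapsto u/c$ has a fixed point among the invariant fractional perfect matchings. We use this $\xi$, so that
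\begin{equation}\label{eq:usage}
u_e\le\ell^{O(1)}\mu_e\qquad\text{for all }e\in E.
\end{equation}

In what follows, all orderings are made using the labels. If a choice cannot be made, we skip it and everything that depends on it. Thus the sets we construct are always defined, and they are local, since each of the $O(\log\ell)$ stages looks only a bounded distance further.

\medskip\noindent\emph{Step 1: the absorber.}
For each entry $f$ of $\cF$ we will choose $m$ plus bundles and $m$ minus bundles. Suppose that $v$ lies in $d_v\ge1$ entries. Take a \emph{superconcentrator} with $md_v$ sources and $md_v$ sinks, and with $O(md_v)$ nodes and arcs~\cite{Pip}. This is an acyclic digraph in which any set of sources can be joined to any equally large set of sinks by vertex-disjoint paths. (It plays the role of Montgomery's templates~\cite{Mon}.) Its sources stand for the plus tokens at $v$ in the bundles, and its sinks for the minus tokens. Every other node gets one further token at $v$ of each sign. The \emph{designated groups} are the bundles, the pair at each internal node, and, for each arc $ab$, the pair formed by the plus token of $a$ and the minus token of $b$.

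Number the tokens required at $v$. By Chernoff's bound for (P1), there are very likely at most $J$ of them. The \emph{candidates} for the $j$th are the present pieces of (P2) with root $v$, index $j$ and the right sign. Choose the first candidate token which is disjoint from $W$ and from all candidates for other required tokens. The candidates for a designated group are the present pieces of (P3) with the corresponding parents. Choose the first whose interior is disjoint from $W$, from all token candidates, and from the interiors of the candidates for other groups.

\begin{claim}\label{cl:select}
Very likely, all these choices can be made.
\end{claim}
\begin{proof}
Let $Z$ be the union of $W$, the token candidates and the interiors of the absorber candidates. We have $\E|\cF|=O(\delta\ell^{2k+1}N)$, so $\Pr(v\in Z)=O(\lambda m\delta\ell^{2k+1})=O(\ell^{-2})$. Consider one of the $N^{O(1)}$ distributions of tokens or interiors, and let $a_v$ be the probability that a sample contains $v$. Then $\sum_va_v=O(1)$ and $\|a\|^2=O(1/D)$. By Lemma~\ref{lem:local}(i), very likely $\sum_{v\in Z}a_v\le1/4$ for all these distributions.

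Now consider any one of the $N^{O(1)}$ possible choices. The switches of the pieces that serve it are independent of whether the choice is required, and of the subset of $Z$ that it must avoid. If that subset has weight at most $1/4$, then the choice fails with probability at most $e^{-\lambda/2}$. A union bound finishes the proof.
\end{proof}

Given some disjoint designated groups, take the positive edges of their absorbers and the negative edges of all the other chosen absorbers. This is a matching which covers exactly these groups and all the interiors. The bundles and the pairs at internal nodes partition the tokens; let $M_0$ be the corresponding matching.

\begin{claim}\label{cl:absorb}
Suppose that all the choices were made. If $X\subseteq W$ and $\one_X=\sum_{f\in\cF}a_f\one_f$ with integers $|a_f|\le m$, then $V(M_0)\cup X$ has a perfect matching.
\end{claim}
\begin{proof}
If $a_f>0$, break up $a_f$ of the minus bundles for $f$. If $a_f<0$, break up $|a_f|$ of the plus bundles. At each vertex $v$, the number of minus tokens released exceeds the number of plus tokens released by $\one_X(v)$. If $v\in X$, then $v$ and one released minus token form an edge, which we use. Join the released sources at $v$ to the remaining released sinks by disjoint paths. Replace the pairs at the internal nodes of these paths by the pairs of their arcs. All remaining tokens are now partitioned into designated groups, and the claim follows.
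\end{proof}

\noindent\emph{Step 2: the nibble.}
Let $U_0:=V\setminus(W\cup V(M_0))$. Given $U_t$, let $\rho_t:=\Pr(v\in U_t)$. If $\rho_t\le\varepsilon$, put $U_{t+1}:=U_t$. Otherwise put $\theta:=\rho_t^{1-k}/(4k)$, and use the pieces of (P4) with index $t$, thinned by their labels, to select each edge $e\subseteq U_t$ with probability $\theta x_e$. Keep the selected edges which meet no other selected edge, and delete their vertices to obtain $U_{t+1}$.

Take a uniform vertex and two independent random edges at it, listing the other vertices of each edge in random order. By (A1), Lemma~\ref{lem:local}(ii) applies to the resulting $(2k-1)$-tuple and its subtuples. So the expected number of edges kept is at least
\[
\theta\,\frac Nk\big(\rho_t^k-D^{-1/2}\big)-\theta^2N\big(\rho_t^{2k-1}+D^{-1/2}\big)\ge\frac{\rho_tN}{8k^2}.
\]
Hence $\rho_{t+1}\le(1-\frac1{8k})\rho_t$, and $U:=U_{t_0}$ satisfies $\Pr(v\in U)\le\varepsilon$.

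\medskip\noindent\emph{Step 3: covering $U$.}
Since $\sum_wP(v,w)^2\le k/D$, the bounded differences inequality shows that very likely
\begin{equation}\label{eq:reserve}
\sum_{e\ni v,\ e\setminus\{v\}\subseteq W}x_e\ge\delta^{k-1}/2\qquad\text{for all }v\in V.
\end{equation}
The candidates for $v\in U$ are the edges $e$ of present flags $(v,e)$ of (P5) with $e\setminus\{v\}\subseteq W$. Choose the first which meets no candidate for another vertex. The set $Z'$ of vertices of $W$ lying in candidates has $\Pr(w\in Z')\le k\lambda\delta^{1-k}\varepsilon=o(\delta^{k-1})$. By Lemma~\ref{lem:local}(i), very likely $\sum_{w\in Z'}P(v,w)\le\delta^{k-1}/4$ for all $v$. The argument of Claim~\ref{cl:select}, with failure probability $e^{-\lambda/4}$, shows that very likely all the choices can be made.

Let $M_1$ consist of the edges chosen in Steps 2 and 3, and let $M:=M_0\cup M_1$. Very likely $M$ is a matching and $X:=V\setminus V(M)$ is contained in $W$.

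\medskip\noindent\emph{Step 4: absorbing $X$.}
The vector $\one_X=\one_V-\partial\one_M$ is the boundary of an integer chain, because $\one_V$ is. The expected number of edges of $M$ at a vertex is the same for all vertices, and it is $1\pm2\delta$. By Lemma~\ref{lem:inverse}(ii), the mean of $\sum_{f\in M}g_e(f)$ is therefore $(k-1)(1\pm2\delta)$. By \eqref{eq:usage} and Lemma~\ref{lem:inverse}(ii), we may apply Lemma~\ref{lem:local}(i) to this sum with $\beta=\ell^{O(1)}\beta_e$. So very likely, for all $e$,
\[
|\ip{g_e}{\one_X}|=\Big|k-1-\sum_{f\in M}g_e(f)\Big|\le2k\delta+D^{1/4}\beta_e.
\]
Thus the chain $z$ given by Lemma~\ref{lem:inverse}(i) for $b=\one_X$ satisfies \eqref{eq:dom}. By Lemma~\ref{lem:integer} and Claim~\ref{cl:absorb}, with probability $1-o(1)$ the set $V(M_0)\cup X$ has a perfect matching. Adding $M_1$ gives a perfect matching of $\cH$.
\end{proof}

\section{Proof of Lemma~\ref{lem:integer}}\label{sec:integer}

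For a countable subset $S$ of a Euclidean space, put $\gamma(S):=\sum_{a\in S}e^{-\pi\|a\|^2}$. By Poisson summation,
\begin{equation}\label{eq:shift}
\gamma(a+L)\le\gamma(L)
\end{equation}
for every lattice $L$ and every vector $a$. For $F\subseteq E$, let $L(F):=\{a\in\Z^F:\partial a=0\}$. Say that an edge $e$ is \emph{cheap for $F$} if $e\in F$, or if there is $a\in\Z^F$ with $\partial a=\one_e$ and $\gamma(a+L(F))\ge\gamma(L(F))/2$. Let $F_1$ be the set of blue edges inside $W$.

\begin{claim}\label{cl:cheap}
There is an invariant $p$ with $\delta^k\sum_ep_e=O(\delta\ell^{2k+1}N)$ such that very likely every edge inside $W$ is cheap for some subset of $F_1$.
\end{claim}
\begin{proof}
Let $\zeta\in\Z^F$ have independent coordinates, with $\Pr(\zeta_f=n)$ proportional to $e^{-\pi n^2}$. Put $h(F):=-\log\Pr(\partial\zeta=0)$. By \eqref{eq:shift}, $0$ is a most likely value of $\partial\zeta$. This has two consequences. First, $h(F)$ is at most the entropy of $\partial\zeta$. Each coordinate of $\partial\zeta$ is an integer of variance at most $N^k$, so $h(F)=O(\ell\,|V(F)|)$. Second, for $e\notin F$, conditioning on $\zeta_e$ shows that $h(F\cup\{e\})-h(F)$ is non-negative, and is at least $c:=\Pr(\zeta_e=1)/2$ if $e$ is not cheap for $F$.

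Let $r:=\lceil\ell^2\rceil$ and $\delta_0:=\delta/r$. Let $W_0$ contain each vertex with probability $\delta_0$, and let $F_0$ contain each edge $e\subseteq W_0$ with probability $q_e$, all independently. Choose an invariant $q\in[0,1]^E$ to maximise
\[
\E\,h(F_0)-\frac c2\,\delta_0^k\sum_eq_e.
\]
Comparison with $q=0$ gives $\delta_0^k\sum_eq_e=O(\ell\delta_0N)$. The partial derivatives at $q$ are constant on orbits, so the derivative in $q_e$ is at most $0$ whenever $q_e<1$. This derivative is at least
\[
c\,\delta_0^k\Big(\Pr\big(e\text{ is not cheap for }F_0\setminus\{e\}\ \big|\ e\subseteq W_0\big)-\frac12\Big).
\]
Hence, whether or not $q_e=1$, given $e\subseteq W_0$ the edge $e$ is cheap for a subset of $F_0$ with probability at least $1/2$.

Put $p_e:=\min(1,rq_e)$; this satisfies the required bound. Given $e\subseteq W$, we can couple $(W,F_1)$ so that it contains $r$ independent copies of $(W_0,F_0)$, each conditioned on $e\subseteq W_0$. So $e$ fails with probability at most $2^{-r}$.
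\end{proof}

To make use of cheap edges we need the following theorem.

\begin{thm}[Regev and Stephens-Davidowitz~\cite{RS}]\label{th:rs}
There is an absolute constant $c_0$ such that the following holds. Let $L$ be a lattice of rank $n\ge1$ whose sublattices, of all ranks, have determinant at least $1$. Then $\gamma(tL)\le3/2$ for all $t\ge c_0\log(2n)$.
\end{thm}

\begin{claim}\label{cl:lattice}
Let $L:=L(F_1)$. There is a sublattice $L'$ such that, if $\Pi$ is the orthogonal projection of $\R^{F_1}$ whose kernel is the span of $L'$, then
\begin{itemize}
\item[(a)] every point of the span of $L'$ is within $\ell^3$ of $L'$ in the supremum norm;
\item[(b)] every non-zero vector of $\Pi L$ has length at least $\ell$;
\item[(c)] if $e$ is cheap for some $F\subseteq F_1$, then $\one_e=\partial a$ for some $a\in\Z^{F_1}$ with $\|\Pi a\|\le1$.
\end{itemize}
\end{claim}
\begin{proof}
Take $t$ with $\ell\le t=O(\ell)$, large enough for Theorem~\ref{th:rs} in all ranks up to $N^k$. Let $L'$ minimise $\det(L')/(4t)^{\operatorname{rank}L'}$ over all sublattices of $L$, where the zero lattice has determinant $1$. The minimum exists because squared determinants are integers, and $L'$ is the intersection of $L$ with a subspace.

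A sublattice of $\Pi L$ of rank $j$ has determinant $\det(L'')/\det(L')$ for some $L''\supseteq L'$ of rank $j+\operatorname{rank}L'$. By minimality this is at least $(4t)^j$, which proves (b). Similarly, a sublattice $\Lambda$ of rank $j$ in the dual lattice $(L')^*$ has determinant at least $\det(L'\cap\Lambda^\perp)/\det(L')\ge(4t)^{-j}$. With $s:=4t^2$, Theorem~\ref{th:rs} now gives
\begin{equation}\label{eq:mass}
\gamma(\tfrac14\Pi L)\le3/2\qquad\text{and}\qquad\gamma(s(L')^*)\le3/2.
\end{equation}

By the second bound and Poisson summation, $\gamma((y+L')/s)$ varies by a factor of at most $3$ as $y$ ranges over the span of $L'$. Fix such a $y$, and choose $w\in(y+L')/s$ with probability proportional to $e^{-\pi\|w\|^2}$. Completing the square gives $\E e^{2\pi\ip w\theta}\le3e^{\pi\|\theta\|^2}$ for every $\theta$. So each coordinate of $sw$ exceeds $\ell^3$ in modulus with probability at most $6e^{-\pi\ell^6/s^2}=o(N^{-k})$. This proves (a).

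Part (c) is clear if $e\in F$. Otherwise take $a$ as in the definition of cheapness, and put $Y:=\Pi a+\Pi L$. The fibres of $\Pi$ on $a+L(F)$ are cosets of $L(F)\cap L'$. By \eqref{eq:shift},
\[
\gamma(L(F))/2\le\gamma(a+L(F))\le\gamma(L(F)\cap L')\,\gamma(Y),
\]
so $\gamma(Y)\ge1/2$. On the other hand,
\[
\gamma(Y)^2=\sum_{w\in\Pi L}e^{-\pi\|w\|^2/2}\sum_{y\in Y}e^{-2\pi\|y+w/2\|^2}\le\gamma(Y)\max_{y\in Y}e^{-\pi\|y\|^2}+2^{-7}.
\]
Here the first term on the right bounds the contribution of $w=0$. For the other $w$, each inner sum is at most $2$ by \eqref{eq:shift} and \eqref{eq:mass}, while $\sum_{w\ne0}e^{-\pi\|w\|^2/2}\le2^{-8}$ by \eqref{eq:mass}. So some $y\in Y$ has $e^{-\pi\|y\|^2}\ge1/4$, and hence $\|y\|\le1$.
\end{proof}

The red edges and flags are used to approximate the real chain $z$. The next claim is a form of sampling by Lewis weights, and its proof follows Talagrand~\cite{Tal} and Cohen and Peng~\cite{CP}.

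\begin{claim}\label{cl:sample}
Let $\phi_i\in\R^n$ be finitely many vectors of length $O(1)$, where $n\le N^k$. Let $R$ contain each index $i$ independently with probability $\sigma_i$, and suppose that there are $N^{O(1)}$ indices. With probability $1-o(1)$, every vector $\sum_iz_i\phi_i$ with $|z_i|\le\sigma_i$ is within $2\ell^3$, in the supremum norm, of some $\sum_{i\in R}c_i\phi_i$ with integers $|c_i|\le2$.
\end{claim}
\begin{proof}
By a theorem of Banaszczyk~\cite{Ban}, combined with~\cite{LSV}, the coefficients in any combination of vectors of length $O(1)$ in $\R^n$ can be rounded up or down to integers with error $O(\sqrt{\log 2n})$ in the supremum norm. So it is enough to find real $c_i\in[-2,2]$ with error $\ell^3$. By separation, this amounts to showing that
\begin{equation}\label{eq:support}
\sum_i\sigma_i|\ip\theta{\phi_i}|\le2\sum_{i\in R}|\ip\theta{\phi_i}|+\ell^3\|\theta\|_1\qquad\text{for all }\theta\in\R^n.
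\end{equation}

We may assume that each $\sigma_i\phi_i$ is non-zero. Let $(y_j)$ list these vectors and $\ell^3$ times each standard basis vector, and put $\|\theta\|_*:=\sum_j|\ip\theta{y_j}|$. Lewis's theorem~\cite{Lew} gives a positive definite matrix $S$ such that
\[
S=\sum_jy_jy_j^{\mathsf T}/w_j,\qquad\text{where } w_j:=\ip{y_j}{S^{-1}y_j}^{1/2}.
\]
From $S\succeq y_jy_j^{\mathsf T}/w_j$ we get $w_j\le1$, so $S\succeq\ell^6I$. Hence $s_i:=\ip{\phi_i}{S^{-1}\phi_i}^{1/2}\le\eta$, where $\eta=O(\ell^{-3})$. Put $c_{ij}:=\ip{\phi_i}{S^{-1}y_j}/w_j$. Then $\phi_i=\sum_jc_{ij}y_j$ and $|c_{ij}|\le\eta$. As $\sum_i\sigma_i\phi_i\phi_i^{\mathsf T}/s_i\preceq S$, we also have $\sum_i\sigma_ic_{ij}^2\le\eta$.

Let $\tau_i$ be independent random signs. Symmetrisation, the contraction principle and Bernstein's inequality give
\begin{align*}
\E\sup_{\|\theta\|_*\le1}\Big|\sum_i(\sigma_i-\one_R(i))|\ip\theta{\phi_i}|\Big|
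&\le4\,\E\sup_{\|\theta\|_*\le1}\Big|\sum_{i\in R}\tau_i\ip\theta{\phi_i}\Big|\\
&\le4\,\E\max_j\Big|\sum_{i\in R}\tau_ic_{ij}\Big|=O(\sqrt{\eta\ell}+\eta\ell)=o(1).
\end{align*}
So with probability $1-o(1)$ the first supremum is at most $1/2$, and this gives \eqref{eq:support}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:integer}]
Take $p$ from Claim~\ref{cl:cheap}, and reveal (R1)--(R3). Very likely the conclusion of that claim holds, and by \eqref{eq:reserve} every $e_v$ exists. It is also very likely that, for every integer chain of size at most $k+1$, one of the clean chains from Lemma~\ref{lem:clean} has all of its vertices outside $S$ in $W$. Indeed, the failure probability for one chain is $\exp(-\Omega(D\delta^{O(1)}))$. Assume all of this, and take $L'$ and $\Pi$ from Claim~\ref{cl:lattice}.

For an edge $e$, let $\hat e$ be the chain $e-\sum_{v\in e\setminus W}e_v$, and extend this linearly to a map $y\mapsto\hat y$. Then
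\[
\partial\hat y=\partial y-\sum_{v\notin W}\partial y(v)\,\one_{e_v}.
\]
So $\partial\hat y$ is always supported in $W$, and it equals $\partial y$ if $\partial y$ is supported in $W$. By our assumptions, $\partial\hat e$ is an integer combination of $O(1)$ edges inside $W$, with bounded coefficients. Claim~\ref{cl:lattice}(c) therefore gives $b_e\in\Z^{F_1}$ with $\partial b_e=\partial\hat e$ and $\|\Pi b_e\|=O(1)$. Write $b(y):=\sum_ey_eb_e$.

If $y$ is an integer relation of size at most $K$, then $b(y)\in L$ and $\|\Pi b(y)\|=O(1)$. Claim~\ref{cl:lattice}(b) forces $\Pi b(y)=0$. By (A3), it follows that
\begin{equation}\label{eq:key}
\Pi b(y)=\Pi b(z)\quad\text{for all real chains $y,z$ with }\partial y=\partial z.
\end{equation}

Now reveal (R4), and apply Claim~\ref{cl:sample}. The indices are the edges $e$, with probability $\nu_e$, and the flags $(w,e)$ with $w\in W$, with probability $x_e$. An index $i$ with edge $e(i)$ has vector $\phi_i:=\Pi b_{e(i)}$. Let $X$ and $z$ be as in the lemma, and let $y$ be an integer chain with $\partial y=\one_X$. By \eqref{eq:dom} and \eqref{eq:key}, there are integers $|c_i|\le2$, for the red indices $i$, such that
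\[
a:=b(y)-\sum_ic_ib_{e(i)}\in\Z^{F_1}
\]
has $\|\Pi a\|_\infty\le2\ell^3$. Apply Claim~\ref{cl:lattice}(a) to $a-\Pi a$. It gives $a'\in a+L'$ with $\|a'\|_\infty\le3\ell^3\le m$. Finally $\one_X=\partial a'+\sum_ic_i\,\partial\widehat{e(i)}$, which has the required form.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:clean}, \ref{lem:inverse} and~\ref{lem:local}}\label{sec:lemmas}

The first proof uses the splitting and elimination operations of~\cite{Kee2}.

\begin{proof}[Proof of Lemma~\ref{lem:clean}]
Regard $y$ as a list of signed edges, and let $Y$ be the set of their vertices. We find the clean chains one at a time. All new vertices are chosen outside $Y$, outside the earlier chains, and distinct from those already used. As long as we have found at most $cD$ chains, for a small constant $c$, there are fewer than $D$ vertices to avoid.

For each entry $\pm e$, use (A1) to choose an edge $f$ consisting of one vertex of $e$ and $k-1$ new vertices. Take a trade $(M^+,M^-)$ for $(e,f)$ from (A2), and replace $\pm e$ by $\pm(M^--(M^+-e))$. The boundary is unchanged, and each new vertex is in one positive and one negative edge. Every entry now has at most one vertex in $Y$. Two entries through the same $v\in Y$ come from different trades, so they meet only in $v$.

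Next, at each $v\in Y$, pair off as many positive entries with negative entries as possible. For each pair $e,-f$, take a trade for $(e,f)$ and replace $e-f$ by $(M^--f)-(M^+-e)$. This removes two entries at $v$. It leaves the numbers of positive and negative entries at the other vertices of $e\cup f$ unchanged, and again puts each new vertex in one edge of each sign. The resulting chain is clean, and it avoids $Y\setminus S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inverse}]
The Kiefer--Wolfowitz theorem~\cite{KW} says that any finite set spanning a space of dimension $d$ carries a probability measure under which every linear functional has maximum square at most $d$ times its mean square. Apply it to the vectors $\one_e$, average over $\Gamma$, and multiply by $N/k$. We get an invariant fractional perfect matching $x'$ with
\begin{equation}\label{eq:kw}
g(f)^2\le k\sum_ex'_eg(e)^2\qquad\text{for all }g\in\R^V\text{ and }f\in E.
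\end{equation}

We work in the image of $\partial$. The operators $S:=\sum_e\mu_e\one_e\one_e^{\mathsf T}$ and $S_0:=\sum_ex_e\one_e\one_e^{\mathsf T}=I+P$ preserve this space and have norm at most $k$. Also $S_0\preceq3S$, and $S$ is invertible by \eqref{eq:kw}. Put $g_e:=PS^{-1}\one_e$.

The chain in (i) has boundary $S_0b-SS^{-1}Pb=b$. Since $S\one_V=k\one_V$ and $P\one_V=(k-1)\one_V$, we have $\ip{g_e}{\one_V}=k-1$. The rest of (ii) follows from \eqref{eq:kw}.

For (iii), let $(w_j)$ be an orthonormal eigenbasis of $S$, with eigenvalues $t_j$. Then
\[
\sum_e\mu_e\beta_e^2=\operatorname{tr}(S^{-1}PSP)=\sum_j\ip{Pw_j}{SPw_j}/t_j.
\]
If $t_j\ge1/6$, the $j$th term is at most $6k\|Pw_j\|^2$. Suppose that $t_j<1/6$. We have $Pw_j=S_0w_j-w_j$ and $\ip{S_0w_j}{SS_0w_j}\le k^2\ip{w_j}{S_0w_j}\le3k^2t_j$, so the $j$th term is at most $8k^2$. Moreover $\ip{w_j}{Pw_j}\le3t_j-1<-1/2$, so this is at most $32k^2\|Pw_j\|^2$. The whole sum is therefore at most $32k^2\sum_{v,w}P(v,w)^2\le32k^3N/D$.
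\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $\omega$ and $\omega'$ be independent copies of the list of switches and labels. Let $I_i$ consist of $i$ and its parents. Call $i$ \emph{available} if each member of $I_i$ is on in $\omega$ or in $\omega'$. Any piece which is present in a mixture of $\omega$ and $\omega'$ is available.

The definition of a scheme gives, for each non-empty set $S$ of pieces,
\[
\sum_{i:\,S\subseteq I_i}\ \prod_{j\in I_i\setminus S}2\pi_j\le\ell^{O(1)},
\]
since the missing parents can be chosen one at a time, each meeting an earlier one. In particular, the expected number of available pieces is at most $\ell^{O(1)}N$.

We use a crude form of polynomial concentration (compare~\cite{KV}). Let $\Sigma$ be the sum of some weights $c_i\in[0,1]$ over the available pieces. Expand $\E\Sigma^q$, and sum over each factor in turn according to the set $S$ in which $I_i$ meets the sets of the earlier factors. This gives
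\[
\E\Sigma^q\le\big(\E\Sigma+((k+2)q)^{k+2}\ell^{O(1)}\big)^q.
\]
Take $q=\lceil\ell^5\rceil$ and apply Markov's inequality. Outside an exceptional event of probability $O(Ne^{-\ell^5})$, every vertex lies in at most $\ell^{O(1)}$ available pieces. In the edge case of (i), the sum of $a_e^2$ over the edges of available pieces is also at most $\ell^{O(1)}\beta^2$.

Suppose that the exceptional event does not occur, and consider two mixtures which differ only at piece $j$. If $j$ is not available, they give the same local set. Otherwise the two local sets differ only within distance $O(\log\ell)$ of $V_j$, where distance is measured using the available pieces. So each $j$ can affect at most $B:=\exp(O((\log\ell)^2))$ vertices or edges, and each of these can be affected by at most $B$ pieces $j$.

For (i), let $f$ be the sum in question, and let $\omega^{(j)}$ be $\omega$ with its $j$th coordinate taken from $\omega'$. By Cauchy--Schwarz,
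\[
\Delta:=\sum_j\big(f(\omega)-f(\omega^{(j)})\big)^2\le B^2\ell^{O(1)}\beta^2.
\]
On the exceptional event, $\Delta\le N^{O(1)}\beta^2$. The moment inequality of Boucheron, Bousquet, Lugosi and Massart~\cite{BBLM} gives $\|f-\E f\|_{L^q}=O(\sqrt q)\,\|\sqrt\Delta\|_{L^q}$ for $q\ge2$. Taking $q=\ell^2$ and applying Markov's inequality proves (i).

For (ii), order the pieces, and let $\omega^{j}$ be $\omega$ with its first $j$ coordinates taken from $\omega'$. Telescoping and exchanging $\omega_j$ with $\omega'_j$ gives the identity (see~\cite{Cha})
\[
\operatorname{Cov}(f,g)=\frac12\sum_j\E\big[(f(\omega)-f(\omega^{(j)}))(g(\omega^{j-1})-g(\omega^j))\big].
\]
Fix the tuple, let $f$ indicate that $v_1\in U$, and let $g$ indicate that $v_2,\dots,v_t\in U$. The $j$th term vanishes unless $j$ can affect both $v_1$ and another $v_i$. Over the random tuple, this has probability at most $2kB^2/(DN)$. There are at most $\ell^{O(1)}N$ available pieces, and the exceptional event is negligible. So the average covariance is at most $\ell^{O(1)}B^2/D$ in modulus. As $\E f=\rho$ for every tuple, (ii) follows by induction on $t$.
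\end{proof}

\section{Proofs of Theorems~\ref{th:cayley}, \ref{th:abelian} and~\ref{th:cube}}\label{sec:apps}

All the trades and relations that we need come from the fact that a grid is the union of its rows and also of its columns.

\begin{proof}[Proof of Theorem~\ref{th:abelian}]
Let $\cH$ consist of the translates of the members of $\cT$. We check (A1)--(A3) with $K=2k$ and with $D/(4k)$ in place of $D$. Giving weight $1/k$ to each of the $N$ translates of a random $T$, and taking expectations, proves (A1).

Let $e\cap f=\{v\}$, and let $Z$ be as in (A2). By (i), we can choose an edge $U\ni0$ whose differences avoid any given set of fewer than $D$ non-zero elements. As $4k^2+2k|Z|<D$, we can ensure that the sums $a+w$ with $a\in e\cup f$ and $w\in U$ are distinct and lie outside $Z$. Then
\begin{align*}
M^+&:=\{e+w:w\in U\}\cup\{a+U:a\in f\setminus\{v\}\},\\
M^-&:=\{f+w:w\in U\}\cup\{a+U:a\in e\setminus\{v\}\}
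\end{align*}
satisfy (A2).

A relation is given by functions $y_T$ on $A$ with $\sum_Ty_T*\one_T=0$. For each character $\chi$, the vector $(\widehat{y_T}(\chi))_{T\in\cT}$ satisfies one linear equation, with coefficients $\widehat{\one_T}(\chi)$. These are not all zero, by (ii). So the solutions are spanned by the vectors with $\widehat{\one_{T'}}(\chi)$ in position $T$, with $-\widehat{\one_T}(\chi)$ in position $T'$, and with zeros elsewhere. By Fourier inversion, every relation is a complex combination of translates of the relations
\[
\sum_{a\in T'}(T+a)-\sum_{a\in T}(T'+a).
\]
Taking real parts proves (A3), and Theorem~\ref{th:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cayley}]
Let $H\subseteq Q_n$ have $h\ge2$ vertices, regarded as subsets of $\{1,\dots,n\}$, and let $G$ have degree $d$. Call a sequence $s_1,\dots,s_n$ of generators \emph{free} if its subset sums are distinct. For such a sequence, $T:=\{\sum_{i\in w}s_i:w\in V(H)\}$ is the vertex set of a copy of $H$. We apply Theorem~\ref{th:abelian} to the vertex sets of all copies of $H$.

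Choose a free sequence one term at a time, uniformly from the at least $d-3^n$ possibilities. A non-zero difference of $T$ is a signed sum of some of the $s_i$. Considering the last of them shows that $\Pr(a\in T-T)\le h^2/(d-3^n)$ for $a\ne0$. This gives (i).

For (ii), let $\Psi(z_1,\dots,z_n):=\sum_{w\in V(H)}\prod_{i\in w}z_i$. The sum of a character $\chi$ over $T$ is $\Psi(\chi(s_1),\dots,\chi(s_n))$. Suppose first that $\chi$ takes no value on all but $5^n$ of the generators. Then we can greedily choose pairs $s_i,s_i'$ with $\chi(s_i)\ne\chi(s_i')$, so that every sequence with one term from each pair is free. A non-zero polynomial of degree at most one in each variable cannot vanish on a product of two-element sets. So one of these sequences gives a non-zero sum.

Otherwise $\chi$ equals some $z$ on all but $5^n$ generators. The generating set is symmetric, so $z=\pm1$. Take a free sequence among these generators. If $z=1$, the sum is $h$. If $z=-1$, these generators define a bipartite graph. By hypothesis the colour classes of $H$ then have different sizes, so $\Psi(-1,\dots,-1)\ne0$. This proves the first assertion.

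For the second, write $X^a$ for the element of the group ring $\Z[A]$ corresponding to $a\in A$, and $[S]:=\sum_{a\in S}X^a$. Let $I$ be the ideal generated by the vertex sets of the copies of $H$. Suppose that $p^b$ exactly divides $h$, with $b\ge1$. As $G$ is connected, there are generators $s_1,\dots,s_n$ and $t_j,t_j'$ $(1\le j\le n+b)$ whose images in $\Z_p^C$ are linearly independent.

Any product of $n$ of the elements $X^{t_j}-X^{t_j'}$, with distinct indices, lies in $I$. To see this, take a maximal set $w\in V(H)$, and take differences of $\Psi$ in each variable belonging to $w$. Let $A_0$ be generated by the $s_i$. Then $h[A_0]\in I$, as $A_0$ contains a copy of $H$. Let $A_j$ be generated by $A_{j-1}$ and $t_j-t_j'$, and let $n_j:=|A_j|/|A_{j-1}|$, which is a multiple of $p$. Then
\[
[A_j]=[A_{j-1}]\big(n_j+(X^{t_j}-X^{t_j'})r_j\big)\qquad\text{for some }r_j\in\Z[A].
\]
In the resulting expansion of $[A_{n+b}]$, each term lies in $I$ or is a multiple of $p^b[A_0]$. Hence $(h/p^b)[A]\in I$. The numbers $h/p^b$ have no common factor as $p$ varies, so $[A]\in I$.
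\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cube}]
We may assume that $k:=|V(H)|\ge2$. Let $(V,E)$ be the hypergraph of copies of $H$ in $G$. Apply Theorem~\ref{th:main} to the hypergraph on $V^3$ whose edges are the axis-parallel copies of members of $E$. It inherits (A1), vertex-transitivity and a signed perfect matching. Two edges use at most two of the three directions. Taking $U$ in a remaining direction, and using (A1) to avoid $Z$, the trade in the proof of Theorem~\ref{th:abelian} gives (A2).

The complex $\partial:\R^E\to\R^V$ has zero homology in degree $0$, by hypothesis. By the K\"unneth formula, its third tensor power has zero homology in degree $1$. This says that the relations are spanned by the differences between the rows and the columns of the grids $e\times f\times\{v\}$ and their permutations. So (A3) holds with $K=2k$.
\end{proof}

\subsection{Tori and designs}\label{sec:further}

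The degree of a torus is too small for Theorem~\ref{th:abelian}, but we can pass to a quotient. This gives the conjecture from~\cite{BMS}. (The signed packing found in the proof could also be used with Theorem~\ref{th:glt}.)

\begin{cor}
Let $q\ge3$ be a power of a prime $p$, and let $H$ be an induced subgraph of $C_q^r$ with $p^b$ vertices. Then $C_q^n$ has a perfect packing by induced copies of $H$ for all large $n$.
\end{cor}
\begin{proof}
We may assume that $b\ge1$. Let $T:=V(H)\subseteq\Z_q^r$. Every non-zero ideal in the group algebra of a $p$-group over $\mathbb F_p$ contains a non-zero fixed vector, and so contains the constant function. Thus $\one=f*\one_T+pg$ for some integer functions $f,g$. Work in $B:=(\Z_q^r)^{b+1}$, modulo the axis-parallel translates of $T$. There the constant function $1$ is congruent to
\[
p^bg^{\otimes b}\otimes\one=g^{\otimes b}\otimes(\one*\one_T),
\]
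which is congruent to $0$. So $B$ has a signed tiling by these translates.

Let $\theta_1,\dots,\theta_t$ be the injective homomorphisms from $B$ to $A:=\Z_q^s$, where $s$ is large. Let $\cT$ consist of the images of the axis-parallel translates of $T$. A random $\theta_j$ maps a non-zero element to a uniformly random element of the same order, so (i) holds with $D=|A|^{\Omega(1)}$. The kernel of any character contains some $\theta_j(B)$, so (ii) holds. Each coset of $\theta_1(B)$ has a signed tiling. So Theorem~\ref{th:abelian} gives a tiling of $A$.

Under the map $B^t\to A$ given by $(b_j)\mapsto\sum_j\theta_j(b_j)$, the preimage of each tile is a disjoint union of axis-parallel translates of $T$. This gives the packing for one value of $n$, and hence for all larger values.
\end{proof}

Finally, fix $s>r\ge1$, and let $\cH$ have the $r$-subsets of an $n$-set as vertices, with one edge for each $s$-subset. Its perfect matchings are the Steiner systems with parameters $(n,s,r)$. Condition (A1) holds with $D=\Omega(n)$. So does (A2): take the clique exchange of~\cite[Lemma 3.1]{Kee2}, place its two designated cliques on $e$ and $f$, and embed the remaining points at random. Each $r$-set of the exchange outside those two cliques contains a random point, so it lies in $Z$ with probability $O(|Z|/n)$. Graver and Jurkat~\cite{GJ} showed that the relations are generated by relations of size $2^{r+1}$, and that the usual divisibility conditions give a signed perfect matching. So Theorem~\ref{th:main} recovers the existence of Steiner systems for all large admissible $n$, first proved in~\cite{Kee}.

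\section{Conclusion}\label{sec:end}

One might hope that symmetry, small codegrees and trades are enough to make divisibility the only obstruction. This is false, even in cyclic groups. Thus neither (A3) nor condition (ii) of Theorem~\ref{th:abelian} can be dropped.

\begin{prop}\label{pr:flux}
For every large multiple $N$ of $6$, there is a translation-invariant $6$-uniform hypergraph on $\Z_N$ which satisfies (A1) and (A2) with $D=\Omega(N)$, and which has a signed perfect matching but no perfect matching.
\end{prop}
\begin{proof}
Let $\sigma(S):=\sum_{v\in S}(-1)^vv\in\Z_N$. The edges are the sets $e$ of three even and three odd elements with $\sigma(e)=\pm1$. A uniformly random edge has any given non-zero difference with probability $O(1/N)$. So (A1) and (A2) follow as in the proof of Theorem~\ref{th:abelian}.

For each $v$, some set of five elements forms an edge with $v$ and also with $v+2$. So $\one_v-\one_{v+2}$ is the boundary of an integer chain. Adding such chains to $N/6$ copies of one edge gives a signed perfect matching. However, $\sigma(\Z_N)=N/2$, which is not a sum of $N/6$ terms $\pm1$ in $\Z_N$.
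\end{proof}

We do not know whether an obstruction of this kind arises in the case excluded from Theorem~\ref{th:cayley}, where $H$ is balanced and $G$ is nearly bipartite.

Our bound on $D$ comes from the logarithmic factors in Section~\ref{sec:integer} and in our union bounds, compounded over the $O(\log\log N)$ rounds of the nibble. We expect that no dependence on $N$ is needed.

\begin{conj}
Theorem~\ref{th:main} holds whenever $D$ is sufficiently large in terms of $k$ and $K$.
\end{conj}

Trades enter the proof only through Lemma~\ref{lem:clean}. Condition (A3) already provides many short relations, although they may cover a vertex more than twice.

\begin{qn}
Does Theorem~\ref{th:main} remain true without (A2)?
\end{qn}

\begin{thebibliography}{99}

\bibitem{Ban} W.~Banaszczyk, \emph{Balancing vectors and Gaussian measures of $n$-dimensional convex bodies}, Random Structures Algorithms \textbf{12} (1998), 351--360.

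\bibitem{BMS} M.~Bonamy, N.~Morrison and A.~Scott, \emph{Partitioning the vertices of a torus into isomorphic subgraphs}, arXiv:1710.07255.

\bibitem{BBLM} S.~Boucheron, O.~Bousquet, G.~Lugosi and P.~Massart, \emph{Moment inequalities for functions of independent random variables}, Ann. Probab. \textbf{33} (2005), 514--560.

\bibitem{Cha} S.~Chatterjee, \emph{A new method of normal approximation}, Ann. Probab. \textbf{36} (2008), 1584--1610.

\bibitem{CP} M.~B. Cohen and R.~Peng, \emph{$\ell_p$ row sampling by Lewis weights}, Proc. 47th ACM Symposium on Theory of Computing (2015), 183--192.

\bibitem{DP} M.~Delcourt and L.~Postle, \emph{Refined absorption: a new proof of the existence conjecture}, arXiv:2402.17855.

\bibitem{GKLO} S.~Glock, D.~K\"uhn, A.~Lo and D.~Osthus, \emph{The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$}, Mem. Amer. Math. Soc. \textbf{284} (2023).

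\bibitem{GJ} J.~E. Graver and W.~B. Jurkat, \emph{The module structure of integral designs}, J. Combin. Theory Ser. A \textbf{15} (1973), 75--90.

\bibitem{Gru} V.~Gruslys, \emph{Decomposing the vertex set of a hypercube into isomorphic subgraphs}, arXiv:1611.02021.

\bibitem{GLTan} V.~Gruslys, I.~Leader and T.~S. Tan, \emph{Tiling with arbitrary tiles}, Proc. London Math. Soc. \textbf{112} (2016), 1019--1039.

\bibitem{GLT} V.~Gruslys, I.~Leader and I.~Tomon, \emph{Partitioning the Boolean lattice into copies of a poset}, J. Combin. Theory Ser. A \textbf{161} (2019), 81--98.

\bibitem{Kee} P.~Keevash, \emph{The existence of designs}, arXiv:1401.3665.

\bibitem{Kee2} P.~Keevash, \emph{A short proof of the existence of designs}, arXiv:2411.18291.

\bibitem{KM} P.~Keevash and R.~Mycroft, \emph{A geometric theory for hypergraph matching}, Mem. Amer. Math. Soc. \textbf{233} (2015).

\bibitem{KSS} P.~Keevash, A.~Sah and M.~Sawhney, \emph{The existence of subspace designs}, arXiv:2212.00870.

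\bibitem{KW} J.~Kiefer and J.~Wolfowitz, \emph{The equivalence of two extremum problems}, Canad. J. Math. \textbf{12} (1960), 363--366.

\bibitem{KV} J.~H. Kim and V.~H. Vu, \emph{Concentration of multivariate polynomials and its applications}, Combinatorica \textbf{20} (2000), 417--434.

\bibitem{KLP} G.~Kuperberg, S.~Lovett and R.~Peled, \emph{Probabilistic existence of regular combinatorial structures}, Geom. Funct. Anal. \textbf{27} (2017), 919--972.

\bibitem{Lew} D.~R. Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. \textbf{63} (1978), 207--212.

\bibitem{LSV} L.~Lov\'asz, J.~Spencer and K.~Vesztergombi, \emph{Discrepancy of set-systems and matrices}, European J. Combin. \textbf{7} (1986), 151--160.

\bibitem{Mon} R.~Montgomery, \emph{Spanning trees in random graphs}, Adv. Math. \textbf{356} (2019), 106793.

\bibitem{Pip} N.~Pippenger, \emph{Superconcentrators}, SIAM J. Comput. \textbf{6} (1977), 298--304.

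\bibitem{PS} N.~Pippenger and J.~Spencer, \emph{Asymptotic behavior of the chromatic index for hypergraphs}, J. Combin. Theory Ser. A \textbf{51} (1989), 24--42.

\bibitem{RS} O.~Regev and N.~Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of Math. \textbf{199} (2024), 1--49.

\bibitem{Res} \emph{Resolutions of random designs and regular hypergraphs}, preprint (2026), arXiv:2612.35504.

\bibitem{Rod} V.~R\"odl, \emph{On a packing and covering problem}, European J. Combin. \textbf{6} (1985), 69--78.

\bibitem{Tal} M.~Talagrand, \emph{Embedding subspaces of $L_1$ into $\ell_1^N$}, Proc. Amer. Math. Soc. \textbf{108} (1990), 363--369.

\end{thebibliography}
\end{document}
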